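\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Infinitely many bubbling solutions]{Infinitely many bubbling solutions of the Brezis--Nirenberg problem in general bounded domains: the dimensions 4 and 5}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $-\Delta u=\lambda u+|u|^{\frac4{N-2}}u$ with Dirichlet condition in an arbitrary smooth bounded domain of $\R^N$. Let $\lambda_1$ be the first Dirichlet eigenvalue. We prove that there are infinitely many sign-changing solutions for every fixed $\lambda>\lambda_1$ if $N=4$, and for every fixed $\lambda\ge\lambda_1$ if $N=5$. More precisely, for every large $k$ there is a solution with $k$ bubbles. No symmetry, convexity or nondegeneracy is assumed. Hence every $\lambda\ge\lambda_1$, and not only every eigenvalue, is a concentration value. We also show that any prescribed number of bubbles occurs near each eigenvalue, in dimension $5$ as well as in dimension $4$.

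\medskip\noindent{\bf Keywords:} Brezis--Nirenberg problem; infinitely many solutions; sign-changing solution; reduction argument; Coulomb energy.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
Let $\Omega\subset\R^N$ be a bounded domain with smooth boundary, and let $\lambda_1<\lambda_2<\cdots$ be the Dirichlet eigenvalues of $-\Delta$. The Brezis--Nirenberg problem
\begin{equation}\label{BN}
-\Delta u=\lambda u+|u|^{\frac4{N-2}}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
is the Euler--Lagrange equation of
\[
J(u)=\frac12\int_\Omega\big(|\nabla u|^2-\lambda u^2\big)-\frac1{2^*}\int_\Omega|u|^{2^*},\qquad 2^*=\frac{2N}{N-2}.
\]
For $N\ge4$ it has a nontrivial solution for every $\lambda>0$. This goes back to \cite{BN,CFP}. The last case, $N=4$ with $\lambda$ an eigenvalue, was settled recently by He, Liu, Wei and Wu \cite{HLWW}.

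Multiplicity depends strongly on the dimension. For $N\ge7$, Devillanova and Solimini \cite{DS} obtained infinitely many solutions for every $\lambda>0$ and every $\Omega$; see \cite{SZ} for sign-changing ones. Their proof rests on a compactness theorem which fails for $N\le6$. In low dimensions, infinitely many solutions have been found in symmetric domains, by Fortunato and Jannelli \cite{FJ} for $N\ge4$ and by Sun, Wei and Yang \cite{SWY} in the three-dimensional ball. In general domains the known results give finitely many solutions, for instance about $(N+1)/2$ pairs in \cite{CW,CSZ}. The recent multi-bubble constructions \cite{PRV1,PRV2} fix the number of bubbles and let $\lambda\to0$. Whether \eqref{BN} has infinitely many sign-changing solutions in a general domain when $N\le6$ is Open question~4 of \cite{LVWW2}; see also Open question~2 there.

The failure of compactness is visible in the \emph{concentration values}. By this we mean the numbers $\overline\lambda$ for which there are solutions $u_n$, with parameters tending to $\overline\lambda$, such that $\|u_n\|_\infty\to\infty$. For $N=4,5$, radial nodal solutions in the ball concentrate at the radial eigenvalues \cite{ABP,AGGPV}. Iacopetti and Vaira \cite{IV} constructed one-bubble solutions as $\lambda\to\lambda_1$ in symmetric domains. Li, Vaira, Wei and Wu \cite{LVWW} then showed that every eigenvalue is a concentration value in every domain. Conversely, a single bubble with zero weak limit can form at $\overline\lambda>0$ only if $\overline\lambda$ is an eigenvalue \cite{HLWW}. This leaves the following question for $N=4,5$.
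\begin{enumerate}
\item[$(Q)$] In a general domain, does concentration occur outside the spectrum? Can it occur at a fixed $\lambda$, so as to give infinitely many solutions?
\end{enumerate}
We show that the answer to both parts is yes for every $\lambda>\lambda_1$.

\subsection{Main results}
Let
\[
U_{\mu,\xi}(x)=\alpha_N\Big(\frac{\mu}{\mu^2+|x-\xi|^2}\Big)^{\frac{N-2}2},\qquad \alpha_N=[N(N-2)]^{\frac{N-2}4},
\]
be the Aubin--Talenti bubble, and let $W_{\mu,\xi}\in H^1_0(\Omega)$ solve $\Delta W_{\mu,\xi}=\Delta U_{\mu,\xi}$. The energy of a bubble is $S_N=S^{N/2}/N$, where $S$ is the Sobolev constant. For $\lambda>\lambda_1$ we set
\begin{equation}\label{I}
I_\lambda=\sup\Big\{\int_\Omega\sigma\,(\Delta+\lambda)^{-1}\sigma\ :\ \sigma\in L^2(\Omega),\ \sigma\ge0,\ \int_\Omega\sigma=1,\ \sigma\perp\ker(\Delta+\lambda)\Big\}.
\end{equation}

\begin{theorem}\label{T1}
Let $N=4$ and $\lambda>\lambda_1$, or $N=5$ and $\lambda\ge\lambda_1$. For every sufficiently large integer $k$, problem \eqref{BN} has a sign-changing solution
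\[
u_k=\sum_{j=1}^kW_{\mu_j,\xi_j}+v_k,\qquad\text{with }\|v_k\|\to0\text{ and }J(u_k)-kS_N\to0\text{ as }k\to\infty .
\]
In particular, \eqref{BN} has infinitely many sign-changing solutions, with unbounded energy. Uniformly in $i\ne j$ we have $\operatorname{dist}(\xi_j,\partial\Omega)\gtrsim1$, $|\xi_i-\xi_j|/\mu_j\to\infty$, and
\begin{enumerate}
\item[(a)] $|\log\mu_j|\sim k$ if $N=4$;
\item[(b)] $\mu_j\sim k^{-1}$ if $N=5$ and $\lambda$ is not an eigenvalue;
\item[(c)] $\mu_j\sim k^{-3}$ if $N=5$ and $\lambda$ is an eigenvalue.
\end{enumerate}
In cases {\rm(a)} and {\rm(b)}, every weak limit of the measures $\frac1k\sum_j\delta_{\xi_j}$ is a maximizer of \eqref{I}.
\end{theorem}

Our second result concerns a fixed number of bubbles. Let $\Xi_\kappa$ be the eigenspace of $\lambda_\kappa$.

\begin{theorem}\label{T2}
Let $\kappa\ge1$ and $k\ge1$ be arbitrary. Put $\lambda=\lambda_\kappa+\ve$ if $N=4$ and $\lambda=\lambda_\kappa-\ve$ if $N=5$. For all small $\ve>0$, problem \eqref{BN} has a sign-changing solution
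\[
u_\ve=\sum_{j=1}^kW_{\mu_j,\xi_j}-y_\ve+\phi_\ve,\qquad y_\ve\in\Xi_\kappa,\quad \|y_\ve\|\to0,\quad\|\phi_\ve\|=o(\|y_\ve\|),\quad J(u_\ve)\to kS_N.
\]
Along subsequences, the following holds as $\ve\to0$.
\begin{enumerate}
\item[(a)] If $N=4$, then $y_\ve/\|y_\ve\|_2\to\eta$, where $\eta$ attains $h_*=\max\{\max_\Omega e: e\in\Xi_\kappa,\ \|e\|_2=1\}$, and $\ve|\log\mu_j|\to8\pi^2kh_*^2/\lambda_\kappa$.
\item[(b)] If $N=5$, then $\ve^{-3/4}y_\ve\to\eta$, where $\eta$ maximizes $\frac12\|e\|_2^2-\frac3{10}\|e\|_{10/3}^{10/3}$ over $e\in\Xi_\kappa$, and $\mu_j\sim\ve^{3/2}$.
\end{enumerate}
In both cases every $\xi_j$ tends to a maximum point of $\eta$.
\end{theorem}

\begin{corollary}\label{C1}
Let $N=4$ or $5$. Every $\lambda\ge\lambda_1$ is a concentration value. For $N=5$ and fixed $\lambda>0$, there are sign-changing solutions $u_n$ with $\|u_n^-\|\to0$ if and only if $\lambda\ge\lambda_1$. For $N=4$ they exist if $\lambda>\lambda_1$ and do not exist if $0<\lambda<\lambda_1$.
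\end{corollary}

\subsection{Further remarks}
One expects infinitely many solutions for every $\lambda>0$, and we do not prove this. The range $0<\lambda<\lambda_1$, the value $\lambda=\lambda_1$ for $N=4$, and the dimensions $3$ and $6$ remain open in general domains. By Corollary~\ref{C1}, the threshold $\lambda_1$ cannot be lowered for solutions of the kind constructed here.

For $N=5$, \cite[Theorem~1.2]{LVWW} requires $k$ to be at most the number of nodal domains of the limiting eigenfunction, so that $k=1$ near $\lambda_1$. It is also asserted there that only finitely many multi-bubble solutions occur. Theorem~\ref{T2} shows that there is no bound on $k$ once the bubbles are allowed to cluster. For $N=4$, \cite[Theorem~1.1]{LVWW} is stated for every $k$. Its reduction keeps the points a fixed distance apart, whereas the maximizing points coincide unless the eigenfunction has $k$ extremal points. Theorem~\ref{T2} covers that situation. We do not recover the solutions of \cite{LVWW} that have bubbles of both signs.

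The mechanism is as follows. In dimensions $4$ and $5$, a positive bubble is in equilibrium at a minimum of a small negative background. In \cite{IV,LVWW} that background is an eigenfunction, which forces $\lambda$ to be near the spectrum. Here the bubbles produce the background themselves. Each one contributes a small multiple of the Green function of $-\Delta-\lambda$, and this function has a negative direction when $\lambda>\lambda_1$. The contribution of a single bubble is too weak, but that of $k$ bubbles is strong enough when $k$ is large. The bubbles repel one another like equal charges, and \eqref{I} plays the role of the Kirchhoff--Routh function.

Several ingredients are borrowed. The ansatz made of bubbles and an eigenfunction comes from \cite{IV,LVWW}. Using the number of bubbles as the parameter is an idea of Wei and Yan \cite{WY}. Maximization over the positions of many peaks, without symmetry, appears for subcritical equations in \cite{LNW,CPS,AW}, and clusters at a maximum point in \cite{KW}. Moving one point of an extremal configuration is a classical device for Fekete points and Coulomb gases; see \cite{Se}. Lemma~\ref{Waz} is a form of Wa\.zewski's retraction principle \cite{Wa}.

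\subsection{Notations}
From now on $N\in\{4,5\}$, and
\[
s=N-2,\quad p=2^*-1,\quad m=\tfrac{2N}{N+2},\quad f(t)=|t|^{p-1}t,\quad F(t)=\tfrac{|t|^{2^*}}{2^*},\quad\gamma=\tfrac1{s|\mathbb S^{N-1}|}.
\]
We write $\|u\|=\|\nabla u\|_2$, $t^\pm=\max\{\pm t,0\}$ and $d(x)=\operatorname{dist}(x,\partial\Omega)$. Integrals without a domain are over $\Omega$. The symbols $\lesssim$, $\sim$, $O$ and $o$ are uniform in $k$ and in the index of the bubble.

\section{Setting of the problem}
Fix $\lambda_*>0$. Let $\lambda$ vary in a compact interval of $(0,\infty)$ that contains $\lambda_*$ and no eigenvalue different from $\lambda_*$. Put $Y=\ker(\Delta+\lambda_*)$, which may be $\{0\}$. Let $\Pi$ and $\Pi_n$ be the $L^2$-projections onto $Y$ and $\Xi_n$, and set
\[
\cH=\{v\in H^1_0(\Omega):\Pi v=0\},\qquad Q(u,v)=\int(\nabla u\cdot\nabla v-\lambda uv),\qquad T=\sum_{\lambda_n\ne\lambda_*}\frac{\Pi_n}{\lambda_n-\lambda}.
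\]
Then $T:H^{-1}\to\cH$ is bounded, and $Q(Tw,v)=\langle w,v\rangle$ for $v\in\cH$. Let $G$ be the kernel of $T$, and let $K_t$ be the kernel of the Dirichlet heat semigroup $P_t$. For $\tau>0$, the spectral expansion gives
\begin{equation}\label{heat}
G=\int_0^\tau e^{\lambda t}K_t\,dt+G^\tau,\qquad G^\tau=\sum_{\lambda_n\ne\lambda_*}\frac{e^{(\lambda-\lambda_n)\tau}}{\lambda_n-\lambda}\Pi_n-\Big(\int_0^\tau e^{(\lambda-\lambda_*)t}dt\Big)\Pi .
\end{equation}
The kernel $G^\tau$ is smooth on $\overline\Omega\times\overline\Omega$ and vanishes on the boundary. Put $g(x)=-\frac\gamma2\log|x|$ if $N=4$ and $g(x)=\frac\gamma{2|x|}$ if $N=5$.

\begin{lemma}\label{Green}
On $\Omega\times\Omega$ we have $|G(x,x')|\lesssim|x-x'|^{-s}$ and $G(x,x')\ge-Cd(x)$. For $x,x',\xi$ in a compact subset of $\Omega$, we have $|\nabla^2_{x,x'}G|\lesssim|x-x'|^{-s-2}$ and
\[
G(x,x')=\gamma|x-x'|^{-s}+\lambda g(x-x')+R_0(\xi)+O(|x-\xi|+|x'-\xi|),
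\]
where $R_0$ is smooth in $\Omega$. In particular $G\ge\gamma|x-x'|^{-s}-C$ on compact sets.
\end{lemma}
\begin{proof}
The first two bounds follow from \eqref{heat} with $\tau=1$, because $K_t$ lies between $0$ and the Gaussian. Let $\Gamma$ be a real radial fundamental solution of $-\Delta-\lambda$. The function $H=G-\Gamma(x-x')$ solves $(-\Delta_x-\Delta_{x'}-2\lambda)H=-2\Pi(x,x')$, so it is smooth in $\Omega\times\Omega$. The Bessel series gives $\Gamma(x)=\gamma|x|^{-s}+\lambda g(x)+\text{const}+O(|x|)$ and the bound on $\nabla^2\Gamma$.
\end{proof}

We parametrize $U_j=U_{\mu_j,\xi_j}$ by $\xi_j$ and by its \emph{charge} $q_j=\int_{\R^N}U_j^p=\alpha_N\gamma^{-1}\mu_j^{s/2}$. Thus $U_j=\gamma q_j(\mu_j^2+|x-\xi_j|^2)^{-s/2}$. We look for solutions
\[
u=Z+\varphi,\qquad Z=\sum_{j=1}^kV_j-y,\qquad V_j=T(U_j^p),\qquad y\in Y,\quad\varphi\in\cH .
\]
Given a small number $\mu$, set
\[
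L=\begin{cases}|\log\mu|,&N=4,\\ 1/\mu,&N=5,\end{cases}\qquad q=\mu^{s/2},\qquad\delta=qL .
\]
Fix $M\ge1$. We call $(y,\mathbf q,\boldsymbol\xi)$ \emph{admissible} if $k\le ML$, $\|y\|\le M\delta$ and, for every $j$,
\begin{equation}\label{adm}
\frac qM\le q_j\le Mq,\qquad d(\xi_j)\ge\frac1M,\qquad\sum_{i\ne j}|\xi_i-\xi_j|^{-s}\le ML .
\end{equation}
In Sections 2--4 the parameters are admissible, $\mu$ is small, and constants may depend on $M$. Replacing $M$ by $2M$ covers a neighbourhood of the admissible set.

Let $r=L^{-1/s}/(4M)$ and $B_j=B(\xi_j,r)$. These balls are disjoint and lie in $\Omega$. Put $\Omega_0=\Omega\setminus\bigcup_jB_j$. When checking exponents, it helps to keep in mind that
\[
q=\mu^{3/2},\qquad\delta=\mu^{1/2},\qquad r\sim\mu^{1/3},\qquad k\lesssim\mu^{-1}\qquad\text{if }N=5 .
\]
If $N=4$, then $q=\mu$, while $\delta/\mu$, $1/r$ and $k$ are bounded by powers of $|\log\mu|$.

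Let $\partial_j^0=q_j\,\partial/\partial q_j$, let $\partial_j^l=\mu_j\,\partial/\partial\xi_{j,l}$ for $1\le l\le N$, and let $\partial_j^*$ be the identity. For $l\in\{*,0,\dots,N\}$ put
\[
\Psi_j^l=\partial_j^lU_j,\qquad\rho_j^l=\partial_j^l(U_j^p)=-\Delta\Psi_j^l,\qquad V_j^l=\partial_j^lV_j=T\rho_j^l .
\]
Note that $f'(U_j)\Psi_j^l=\rho_j^l$ for $l\ge0$, whereas $f'(U_j)\Psi_j^*=p\rho_j^*$.

\begin{lemma}\label{basic}
The following estimates hold.
\begin{enumerate}
\item[(i)] $|\rho_j^l|+|\partial_j^{l'}\rho_j^l|\lesssim U_j^p$, $|\Psi_j^l|+|V_j^l|\lesssim U_j$ and $|V_j^l-\Psi_j^l|\lesssim\delta$.
\item[(ii)] In $B_j$ we have $\sum_{i\ne j}U_i+|Z-U_j|\lesssim\delta\lesssim U_j$. In $\Omega_0$ we have $\sum_iU_i+|Z|\lesssim\delta$. Moreover $\sum_{i\ne j}\sup_{B_i}U_j\lesssim\delta$.
\item[(iii)] $\|U_j\|_m+\|U_j^{p-1}\|_m\lesssim q$ and $\int_{\R^N}U_i^pU_j\lesssim q^2|\xi_i-\xi_j|^{-s}$ for $i\neq j$.
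\item[(iv)] $\delta^2\int_{B_j}U_j^{p-1}+\delta\int_{\R^N\setminus B_j}U_j^p+\delta^pqr^2\lesssim\mu^{10/3}$, $\delta^pq\lesssim\mu^{8/3}$ and $k\mu^{10/3}\lesssim\mu^{7/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first bounds come from the explicit formulas, from $|G|\lesssim|x-x'|^{-s}$ and from $U_j=\gamma|\cdot|^{-s}*U_j^p$. Next,
\begin{equation}\label{diff}
(V_j^l-\Psi_j^l)(x)=\int_{\R^N}\big(G(x,x')1_\Omega(x')-\gamma|x-x'|^{-s}\big)\rho_j^l(x')\,dx' .
\end{equation}
The region $|x'-\xi_j|>\frac1{2M}$ contributes $O(q\mu^2)$. Elsewhere the kernel is $O(1+|g(x-x')|)$, which contributes $O(qL)$.

(ii) If $\xi_j$ is a centre nearest to $x$, then $|x-\xi_i|\ge\frac12|\xi_i-\xi_j|$ for all $i\neq j$. Now use \eqref{adm}, (i) and $qr^{-s}\sim\delta$.

(iii) and (iv) follow by direct integration. The first bound in (iii) uses $sm<N<4m$, which holds because $N<6$. For (iv), $\int_{B_j}U_j^{p-1}$ is $O(\mu^2r)$ if $N=5$ and $O(\mu^2L)$ if $N=4$, and $\int_{|x-\xi_j|>D}U_j^p\lesssim q\mu^2D^{-2}$.
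\end{proof}

\section{The nonlinear projected problem}
For $v\in\cH$ we have $J'(Z)[v]=\int\cE v$, where $\cE=\sum_jU_j^p-f(Z)$. By Lemma~\ref{basic}(ii),
\begin{equation}\label{Ept}
\cE=-f'(U_j)(Z-U_j)+O(\delta^2U_j^{p-2})=O(\delta U_j^{p-1})\ \text{ in }B_j,\qquad\cE=O(\delta^p)\ \text{ in }\Omega_0 .
\end{equation}
Below, $|c|$ is the Euclidean norm of a vector $c=(c_j^l)$.

\begin{lemma}\label{err}
We have
\[
\|\cE\|_m\lesssim\mu^{7/6},\qquad\|f'(Z)\|_m\lesssim\mu^{2/3},\qquad\|f'(Z)V_j^l-f'(U_j)\Psi_j^l\|_m\lesssim q\delta .
\]
The matrix $\mathbf M=\big(\int\rho_j^lV_i^{l'}\big)$ differs by $O(q\delta)$ in operator norm from a diagonal matrix whose entries are positive constants depending only on $l$. Finally,
\[
\Big\|\sum c_j^l\rho_j^l\Big\|_{H^{-1}}+\Big\|\sum c_j^lV_j^l\Big\|\lesssim|c| .
\]
\end{lemma}
\begin{proof}
By \eqref{Ept} and Lemma~\ref{basic},
\[
\|\cE\|_m\lesssim k^{1/m}q\delta+\delta^p\lesssim\mu^{7/6},\qquad\|f'(Z)\|_m\lesssim k^{1/m}q+\delta^{p-1}\lesssim\mu^{2/3}.
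\]
The function in the third norm is $O(\delta U_j^{p-1})$ in $B_j$, $O(\delta^{p-1}U_j)$ in $\Omega_0$, and $O(U_i^{p-1}U_j)$ in $B_i$ for $i\ne j$. Each of these three parts has norm $O(q\delta)$, by (ii) and (iii) of Lemma~\ref{basic}.

The entries of $\mathbf M$ with $i=j$ equal $\int_{\R^N}\nabla\Psi_j^l\cdot\nabla\Psi_j^{l'}+O(q\delta)$. These integrals are scale invariant and vanish for $l\ne l'$. The other entries are $O(q^2|\xi_i-\xi_j|^{-s})$, so their row and column sums are $O(q\delta)$, and Schur's test applies. The same test gives
\[
\Big\|\sum c_j^l\rho_j^l\Big\|_{H^{-1}}^2\lesssim\sum|c_j^l||c_i^{l'}|\int_{\R^N}U_j^pU_i\lesssim|c|^2 .\qedhere
\]
\end{proof}

Let $U$ and $\rho^l$ correspond to $\mu_j=1$ and $\xi_j=0$. We use the following known inequality \cite[Appendix~D]{R}, \cite{BE}: if $h\in D^{1,2}(\R^N)$ and $\int_{\R^N}\rho^lh=0$ for all $l\in\{*,0,\dots,N\}$, then
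\begin{equation}\label{gap}
\int_{\R^N}f'(U)h^2\le\frac N{N+4}\int_{\R^N}|\nabla h|^2 .
\end{equation}

\begin{lemma}\label{local}
There is $C$ such that, for every ball $B$ centred at $0$ with sufficiently large radius and every $h\in H^1(B)$ with mean zero,
\[
\int_Bf'(U)h^2\le\frac34\int_B|\nabla h|^2+C\sum_l\Big(\int_B\rho^lh\Big)^2 .
\]
\end{lemma}
\begin{proof}
Otherwise there are functions $h_n$ on balls $B^n$ with radii tending to infinity, such that $\int_{B^n}f'(U)h_n^2=1$, $\int_{B^n}|\nabla h_n|^2\le\frac43$ and $\int_{B^n}\rho^lh_n\to0$. The Sobolev--Poincar\'e inequality is scale invariant, so $h_n$ is bounded in $L^{2^*}(B^n)$. A weak limit $h$ lies in $D^{1,2}(\R^N)$ and satisfies $\int_{\R^N}\rho^lh=0$. Since $f'(U)\in L^{N/2}(\R^N)$, it also satisfies $\int_{\R^N}f'(U)h^2=1$. This contradicts \eqref{gap}, as $\frac N{N+4}<\frac34$.
\end{proof}

Let $\mathcal K^\perp=\{\varphi\in\cH:\int\rho_j^l\varphi=0\text{ for all }j\text{ and }0\le l\le N\}$. From now on the multipliers $c_j^l$ have indices $0\le l\le N$.

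\begin{proposition}\label{lin}
For every $w\in H^{-1}$ there is a unique pair $(\varphi,c)$ with $\varphi\in\mathcal K^\perp$ and
\begin{equation}\label{lineq}
Q(\varphi,v)-\int f'(Z)\varphi v=\langle w,v\rangle+\sum c_j^l\int\rho_j^lv\qquad\text{for all }v\in\cH .
\end{equation}
Moreover $\|\varphi\|+|c|\lesssim\|w\|_{H^{-1}}$.
\end{proposition}
\begin{proof}
By the Fredholm alternative it suffices to prove the estimate. Test \eqref{lineq} with $\sum c_j^lV_j^l$. By Lemma~\ref{err} the left side is $O(k^{1/2}q\delta|c|\|\varphi\|)$, and $k^{1/2}q\delta\to0$. Hence
\[
|c|\lesssim\|w\|_{H^{-1}}+o(1)\|\varphi\| .
\]
Next put $b_j=\int\rho_j^*\varphi$ and test with $\sum b_jV_j$. The left side is $(1-p)|b|^2+o(1)|b|\|\varphi\|$, so $|b|$ satisfies the same bound as $|c|$.

Suppose that the estimate fails. Along a sequence with $\mu\to0$ we then have $\|\varphi\|=1$ and $w\to0$, hence $|b|+|c|\to0$. Since $\|f'(Z)\|_m\to0$, any weak limit $\varphi_0\in\cH$ satisfies $Q(\varphi_0,v)=0$ for all bounded $v\in\cH$, with the limiting value of $\lambda$. Thus $\varphi_0=0$ and $\|\varphi\|_2\to0$. Testing with $\varphi$ now gives $\int f'(Z)\varphi^2\to1$.

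Let $\overline\varphi_j$ be the mean of $\varphi$ on $B_j$. By Lemma~\ref{basic}(iv),
\[
\sum_j\overline\varphi_j^2\int_{B_j}U_j^{p-1}\lesssim r^{-N}\delta^{-2}\mu^{10/3}\|\varphi\|_2^2\to0 .
\]
Since $q^2\lesssim\int_{B_j}U_j^{p-1}$, also $\sum_jq^2\overline\varphi_j^2\to0$. The $L^m$-norm of $U_j^p$ outside $B_j$ is $O((\mu/r)^{(N+2)/2})$. Therefore, summing over all $j$ and over $l\in\{*,0,\dots,N\}$,
\[
\sum\Big(\int_{B_j}\rho_j^l(\varphi-\overline\varphi_j)\Big)^2\lesssim|b|^2+k(\mu/r)^{N+2}+\sum_jq^2\overline\varphi_j^2\to0 .
\]
Apply Lemma~\ref{local}, rescaled, to $\varphi-\overline\varphi_j$ on each $B_j$ and add the results. This gives $\sum_j\int_{B_j}f'(U_j)\varphi^2\le\frac34+o(1)$. Finally, $f'(Z)\le\frac65\sum_jf'(U_j)1_{B_j}+C\delta^{p-1}$ by Lemma~\ref{basic}(ii). Hence $\int f'(Z)\varphi^2\le\frac9{10}+o(1)$, a contradiction.
\end{proof}

\begin{proposition}\label{fix}
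There are $\varphi\in\mathcal K^\perp$ and $c$, of class $C^1$ in $(y,\mathbf q,\boldsymbol\xi)$, such that $\|\varphi\|+|c|\lesssim\mu^{7/6}$ and
\begin{equation}\label{proj}
J'(Z+\varphi)[v]=\sum c_j^l\int\rho_j^lv\qquad\text{for all }v\in\cH .
\end{equation}
\end{proposition}
\begin{proof}
Put $\cN(\varphi)=f(Z+\varphi)-f(Z)-f'(Z)\varphi$. Then \eqref{proj} is \eqref{lineq} with $w=-\cE+\cN(\varphi)$. We have $p>2$ and $\|Z\|_{2^*}^{p-2}\lesssim k^{(p-2)/2^*}\lesssim\mu^{-1/10}$. So for $\|\varphi_1\|,\|\varphi_2\|\le1$, H\"older's inequality gives
\begin{equation}\label{Nest}
\|\cN(\varphi_1)-\cN(\varphi_2)\|_m\lesssim\mu^{-1/10}(\|\varphi_1\|+\|\varphi_2\|)\|\varphi_1-\varphi_2\| .
\end{equation}
By Lemma~\ref{err} and Proposition~\ref{lin}, the contraction principle applies in a ball of radius $C\mu^{7/6}$. The linearization of \eqref{proj} and of the constraints with respect to $(\varphi,c)$ is invertible, by Proposition~\ref{lin}, \eqref{Nest} and the invertibility of $\mathbf M$. The implicit function theorem gives the $C^1$ dependence.
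\end{proof}

\section{The finite dimensional problem}
Define the reduced energy $\cJ(y,\mathbf q,\boldsymbol\xi)=J(Z+\varphi)$.

\begin{lemma}\label{nat}
At a critical point of $\cJ$, the function $u=Z+\varphi$ solves \eqref{BN}. Moreover
\begin{equation}\label{shape}
\Big\|u-\sum_jW_{\mu_j,\xi_j}+y\Big\|\lesssim kq+\mu^{7/6}.
\end{equation}
\end{lemma}
\begin{proof}
Use \eqref{proj} and differentiate the constraints $\int\rho_i^{l'}\varphi=0$. This gives
\begin{equation}\label{dJ}
\partial_j^l\cJ=J'(u)[V_j^l]-\sum_{l'}c_j^{l'}\int(\partial_j^l\rho_j^{l'})\varphi,\qquad\partial_y\cJ[e]=-J'(u)[e]\quad(e\in Y).
\end{equation}
At a critical point, the first identity reads $(\mathbf M+O(\|\varphi\|))c=0$, with $\mathbf M$ restricted to the indices $l\ge0$. So $c=0$, and $J'(u)$ vanishes on $\cH$. By the second identity it vanishes on $Y$.

For $W=W_{\mu_j,\xi_j}$ we have $V_j-W=\lambda TW-\Pi W$ and $0\le W\le U_j$. Hence $\|V_j-W\|\lesssim\|U_j\|_m\lesssim q$, and \eqref{shape} follows.
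\end{proof}

By scaling,
\begin{equation}\label{psi}
\lambda\iint_{\R^N\times\R^N}U_j^p(x)g(x-x')U_j^p(x')\,dx\,dx'=2\psi(q_j)+c_\lambda q_j^2,\qquad\psi(t)=\begin{cases}at^2\log\frac1t,&N=4,\\ at^{4/3},&N=5.\end{cases}
\end{equation}
Here $c_\lambda$ is a constant and $a$ is a positive multiple of $\lambda$. For $N=4$, $a=\lambda\gamma/4=\lambda/(16\pi^2)$. Put $R=R_0+c_\lambda$ and $G_{ij}=G(\xi_i,\xi_j)$.

\begin{lemma}\label{ints}
For $l\in\{*,0\}$, up to errors $O(\mu^{13/6}/k)$,
\begin{gather*}
\int\rho_j^ly=q_jy(\xi_j),\qquad\sum_{i\ne j}\int\rho_j^lV_i=\sum_{i\ne j}q_iq_jG_{ij},\\
\int\rho_j^l(V_j-U_j)=R(\xi_j)q_j^2+\begin{cases}2\psi(q_j),&l=*,\\ q_j\psi'(q_j),&l=0.\end{cases}
\end{gather*}
\end{lemma}
\begin{proof}
Both $\rho_j^*$ and $\rho_j^0$ are radial about $\xi_j$ and have integral $q_j$ over $\R^N$. Also $\int U_j^p|x-\xi_j|\lesssim q\mu$ and $\int U_j^p|x-\xi_j|^2\lesssim q\mu^2|\log\mu|$. Taylor's formula therefore gives the first identity with error $O(q\delta\mu^2|\log\mu|)$.

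For the second, write $\int\rho_j^lV_i=\iint\rho_j^l(x)G(x,x')U_i^p(x')$ and put $D=\frac14\min\{|\xi_i-\xi_j|,1/M\}$. The region where $|x-\xi_j|>D$ or $|x'-\xi_i|>D$ contributes $O(q^2\mu^2D^{-s-2})$. In the remaining region we expand $G$ to second order about $(\xi_j,\xi_i)$, and the linear terms vanish by symmetry. The total error is $O(q^2\mu^2|\log\mu|\,|\xi_i-\xi_j|^{-s-2})$. By \eqref{adm}, its sum over $i$ is $O(q\delta\mu^2r^{-2}|\log\mu|)=O(\mu^{10/3}|\log\mu|)$.

For the third, insert \eqref{diff} and use Lemma~\ref{Green}. Points outside $B(\xi_j,\frac1{2M})$ contribute $O(q^2\mu^2)$. We obtain
\[
\int\rho_j^l(V_j-U_j)=\lambda\iint_{\R^N\times\R^N}\rho_j^l(x)g(x-x')U_j^p(x')\,dx\,dx'+R_0(\xi_j)q_j^2+O(q^2\mu).
\]
The first term on the right is \eqref{psi} if $l=*$, and $\frac12\partial_j^0$ of \eqref{psi} if $l=0$. Each of the three errors, multiplied by $k$, is $O(\mu^{13/6})$.
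\end{proof}

The model for the reduced energy is
\begin{equation}\label{model}
\cJ_0=\frac12Q(y,y)-\int F(y)+\sum_jq_jy(\xi_j)-\frac12\sum_{i\ne j}q_iq_jG_{ij}-\sum_j\Big(\psi(q_j)+\frac12R(\xi_j)q_j^2\Big).
\end{equation}
In case (b) of Theorem~\ref{T1} we need one more term. Let $\widetilde F(t)=F(\min\{|t|,\delta|\log\mu|\})$ and
\[
\cT(y,\mathbf q,\boldsymbol\xi)=\int\big(\widetilde F(Z)-\widetilde F(y)\big).
\]
This is defined for all $q_j\ge0$ and $\xi_j\in\Omega$, admissible or not, with $V_j=0$ when $q_j=0$. The operator $T$ is bounded on $L^1$, and $\|\partial(U_j^p)/\partial q_j\|_1\lesssim1$. Hence
\begin{equation}\label{TLip}
\cT\text{ is Lipschitz in each }q_j\text{ with constant }O\big((\delta|\log\mu|)^p\big),\quad\text{and }\cT=0\text{ at }\mathbf q=0.
\end{equation}
In particular, on the admissible set $\cT=O(\mu^{13/6})$ if $N=4$, or if $N=5$ and $k\lesssim\mu^{-1/3}$.

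\begin{proposition}\label{exp}
On the admissible set,
\begin{gather}
\cJ=kS_N+\cJ_0-\cT+O(\mu^{13/6}),\label{C0}\\
\sum_j|\partial_j^0(\cJ-\cJ_0)|+\delta\,|\partial_y(\cJ-\cJ_0)|\lesssim k^{1/2}\mu^{13/6}.\label{C1est}
\end{gather}
In particular $\cJ=kS_N+O(\delta^2)$.
\end{proposition}
\begin{proof}
\emph{The energy.} Testing \eqref{proj} with $\varphi$ gives $J''(Z)[\varphi,\varphi]=\int(\cN(\varphi)-\cE)\varphi$. By Taylor's formula and \eqref{Nest}, $\cJ=J(Z)+O(\mu^{7/3})$. Now
\[
J(Z)=\frac12Q(y,y)+\frac12\sum_{i,j}\int U_j^pV_i-\int F(Z),
\]
and in $B_j$ we have $F(Z)=F(U_j)+U_j^p(Z-U_j)+O(\delta^2U_j^{p-1})$. Outside $B_j$ we have $|Z-U_j|\lesssim\delta+\sum_{i\ne j}U_i1_{B_i}$, and $\sum_{i\ne j}\int_{B_i}U_j^pU_i\lesssim\delta^pqr^2$. So by Lemma~\ref{basic}(iv),
\begin{equation}\label{tail}
\int_{\Omega\setminus B_j}U_j^p|Z-U_j|+\int_{\R^N\setminus B_j}U_j^{2^*}\lesssim\mu^{10/3}.
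\end{equation}
It follows that
\begin{align*}
J(Z)={}&kS_N+\frac12Q(y,y)+\sum_j\int U_j^py-\frac12\sum_{i\ne j}\int U_j^pV_i\\
&-\frac12\sum_j\int U_j^p(V_j-U_j)-\int_{\Omega_0}F(Z)+O(\mu^{7/3}).
\end{align*}
We have $F(Z)=\widetilde F(Z)$ in $\Omega_0$, $F(y)=\widetilde F(y)$ in $\Omega$, and $\int_{B_j}\widetilde F(Z)\lesssim\mu^{10/3}|\log\mu|^{2^*}$. Lemma~\ref{ints} now gives \eqref{C0}.

\emph{The derivatives in $q_j$.} By \eqref{dJ} and Lemma~\ref{err},
\[
\partial_j^0\cJ=\int\cE V_j^0-\int\cN(\varphi)V_j^0+O\Big(\Big(q\delta+\sum_l|c_j^l|\Big)\|\varphi\|\Big).
\]
The $O$-terms have sum $O(k^{1/2}\mu^{7/3})$. Since $\|\sum\pm V_j^0\|\lesssim k^{1/2}$, \eqref{Nest} gives
\[
\sum_j\Big|\int\cN(\varphi)V_j^0\Big|\lesssim k^{1/2}\mu^{7/3-1/10}\le k^{1/2}\mu^{13/6}.
\]
By \eqref{Ept}, in $B_j$ we have $\cE V_j^0=-\rho_j^0(Z-U_j)+O(\delta^2U_j^{p-1})$. The integral of $|\cE V_j^0|$ is $O(\delta^pq)$ over $\Omega_0$ and $O(\mu^{10/3})$ over $\bigcup_{i\ne j}B_i$. With \eqref{tail} and Lemma~\ref{ints},
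\[
\int\cE V_j^0=-\int\rho_j^0(Z-U_j)+O(\mu^{8/3})=\partial_j^0\cJ_0+O(\mu^{8/3}+\mu^{13/6}/k).
\]
Since $k\mu^{8/3}\lesssim k^{1/2}\mu^{13/6}$, this proves the first part of \eqref{C1est}.

\emph{The derivative in $y$.} Let $e\in Y$ with $\|e\|=1$. By \eqref{dJ},
\[
\partial_y(\cJ-\cJ_0)[e]=\int\big(f(Z+\varphi)-f(Z)\big)e+\int\big(f(Z)+f(y)\big)e-\sum_jq_je(\xi_j).
\]
The first integral is $O(\|f'(Z)\|_m\|\varphi\|+\|\cN(\varphi)\|_m)=O(\mu^{11/6})$, and $\delta\le\mu^{1/2}$. In the second, the integral over $B_j$ is $q_je(\xi_j)+O(\mu^{10/3}|\log\mu|/\delta)$, because $f(Z)+f(y)=U_j^p+O(\delta U_j^{p-1})$ there. In $\Omega_0$ we have $|f(Z)+f(y)|\lesssim\delta^{p-1}\sum_jU_j$, which contributes $O(k\mu^{8/3}/\delta)$. This completes \eqref{C1est}. Finally, each term of $\cJ_0$ and $\cT$ is $O(\delta^2)$, since $kq\lesssim\delta$.
\end{proof}

\section{Solving the reduced problem: proof of the theorems}
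The critical points in Theorem~\ref{T1} are of minimum type in a bounded number of variables and of maximum type in all the others. The next lemma needs derivative estimates only in the former. This is why \eqref{C1est} does not involve the positions.

\begin{lemma}\label{Waz}
Let $B\subset\R^n$ be a closed ball centred at $0$, and let $D$ be a compact subset of a $C^2$ manifold without boundary. Let $\Phi(X,z)$ be $C^1$ near $B\times D$. Suppose that $X\cdot\partial_X\Phi>0$ on $\partial B\times D$, and that some $z_*\in D$ satisfies
\[
\min_B\Phi(\cdot,z_*)>\max_{B\times\partial D}\Phi .
\]
Then $\Phi$ has a critical point in $B\times D$.
\end{lemma}
\begin{proof}
Suppose not. Approximating the gradient, we find a $C^1$ vector field $v$ with $d\Phi(v)\ge c>0$ on $B\times D$, which points strictly out of $B$ on $\partial B\times D$. Follow its flow from $(X,z_*)$. The function $\Phi$ increases, so the trajectory cannot meet $B\times\partial D$ and cannot stay in $B\times D$ forever. It therefore exits transversally through $\partial B\times D$. The $X$-component of the exit point defines a continuous retraction of $B$ onto $\partial B$, which is impossible.
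\end{proof}

\subsection{Almost optimal configurations}\label{gas}
Here $\lambda=\lambda_*>\lambda_1$. Let $e_1>0$ be a first eigenfunction; it is orthogonal to $Y$. Put $\beta=2$ if $N=4$ and $\beta=\frac43$ if $N=5$. A \emph{configuration} $z=(\boldsymbol\theta,\boldsymbol\xi)$ consists of weights $\theta_j>0$ and distinct points $\xi_j\in\Omega$, $1\le j\le k$. Set
\[
\sigma_z=\frac1k\sum_j\theta_j\delta_{\xi_j},\qquad\fm_z(y,y')=\int yy'\,d\sigma_z\quad(y,y'\in Y),\qquad\Lambda_0(z)=-\frac1{2k}\sum_{i\ne j}\theta_i\theta_jG_{ij},
\]
and
\[
\cM=\Big\{z:\sum_j\theta_j^\beta=k,\ \Pi\sigma_z=0\Big\},\qquad\Lambda_0^*=\sup_{\cM}\Lambda_0 .
\]
On $\cM$ the mass of $\sigma_z$ is at most $1$, by H\"older's inequality. For $(t,\zeta)\in\R\times Y$, let $z_{t,\zeta}$ have the same points as $z$ and the weights $\theta_je^{t+\zeta(\xi_j)}$. We shall use the following fact twice.
\begin{enumerate}
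\item[$(*)$] Suppose that $\fm_z(y,y)\gtrsim\|y\|^2$ on $Y$ and $|\frac1k\sum_j\theta_j^\beta-1|+\|\Pi\sigma_z\|\lesssim\vartheta$, with $\vartheta$ small. Then $z_{t,\zeta}\in\cM$ for some $(t,\zeta)=O(\vartheta)$.
\end{enumerate}
Indeed, the function $\zeta\mapsto\int e^\zeta d\sigma_z$ is uniformly convex on the unit ball of $Y$, and its gradient at $0$ is $O(\vartheta)$. Take for $\zeta$ its critical point, and then normalize with $t$. By the implicit function theorem, $\cM$ is a smooth manifold wherever $\fm_z$ is positive definite. Near such points, $(t,\zeta,z)\mapsto z_{t,\zeta}$ is a local diffeomorphism from $\R\times Y\times\cM$ to the space of configurations.

\begin{lemma}\label{mean}
We have $0<I_\lambda<\infty$ and $\Lambda_0^*=\frac k2(I_\lambda+o(1))$. If $z_k\in\cM$ and $\Lambda_0(z_k)\ge\Lambda_0^*-o(k)$, then every weak limit of $\sigma_{z_k}$ is a maximizer of \eqref{I}. Moreover $\sum_j|\theta_j-1|=o(k)$ and $\max_j\theta_j^\beta=o(k)$.
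\end{lemma}
\begin{proof}
The functional in \eqref{I} is $-\int\sigma T\sigma$. It is bounded above because $G\ge-C$, and it is positive at $\sigma=e_1/\int e_1$.

Let $\sigma$ be a competitor in \eqref{I}, and draw $\xi_1,\xi_2,\dots$ independently with density $\sigma$. The kernel $G$ is integrable against $\sigma\otimes\sigma$. By the strong law for $U$-statistics \cite[\S5.4]{Sf}, almost surely $k^{-2}\sum_{i\ne j}G_{ij}\to\int\sigma T\sigma$ and $k^{-2}\sum_{i\ne j}|G_{ij}|$ stays bounded. With $\theta_j=1$ we also have $\Pi\sigma_z\to0$ and $\fm_z(y,y)\to\int y^2\sigma$. This limit is positive for $y\ne0$, since $y$ is real analytic. Correcting the weights by $(*)$, we get $\liminf2\Lambda_0^*/k\ge I_\lambda$.

Now let $z_k$ be as in the statement. Along a subsequence, $\sigma_{z_k}\rightharpoonup\sigma$ on $\overline\Omega$ and $2\Lambda_0(z_k)/k\to\ell\ge I_\lambda$. Clearly $\Pi\sigma=0$. In \eqref{heat} drop the nonnegative integral over $(0,\tau')$, where $0<\tau'<\tau$. The remaining kernel is continuous. Its diagonal terms are negligible, because $k^{-2}\sum\theta_j^2\le k^{-1/2}$. Letting $k\to\infty$ and then $\tau'\to0$, we obtain
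\begin{equation}\label{hf}
-\ell\ge\int_0^\tau e^{\lambda t}\|P_{t/2}\sigma\|_2^2\,dt+e^{\lambda\tau}\int(P_{\tau/2}\sigma)\,T(P_{\tau/2}\sigma)\ge\tau\|P_{\tau/2}\sigma\|_2^2-e^{\lambda\tau}I_\lambda\,\sigma(\Omega)^2 .
\end{equation}
For the second inequality we used that $P_{\tau/2}\sigma$ is nonnegative, orthogonal to $Y$, and of mass at most $\sigma(\Omega)\le1$. Letting $\tau\to0$ gives $\ell=I_\lambda$ and $\sigma(\Omega)=1$. It also shows that $\|P_{\tau/2}\sigma\|_2^2\le I_\lambda(e^{\lambda\tau}-1)/\tau$ stays bounded, so $\sigma\in L^2$. The middle member of \eqref{hf} then equals $\int\sigma T\sigma$, and $\sigma$ is a maximizer.

Finally, $\sigma(\Omega)=1$ means that $\sum\theta_j=k-o(k)$. So the nonnegative numbers $\theta_j^\beta-1-\beta(\theta_j-1)$ have sum $o(k)$, which gives the last two claims.
\end{proof}

We call $\cP=\cP_k$ a \emph{small perturbation} if it has the following properties. It is continuous on $[0,\infty)^k\times\Omega^k$ and vanishes at $\boldsymbol\theta=0$. It does not depend on $\xi_j$ when $\theta_j=0$. It is Lipschitz in each $\theta_j$ with constant $O(k^{-3/5})$. Then $\cP=O(k^{2/5})$ on $\cM$. Put $\Lambda=\Lambda_0+\cP$ and $\Lambda^*=\sup_\cM\Lambda$.

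The next lemma is the key step. It shows that in an almost optimal configuration \emph{every} bubble is well placed.

\begin{lemma}\label{move}
There is $\ve_0\in(0,1)$ such that, for large $k$, every $z$ in $D=\{z\in\cM:\Lambda(z)\ge\Lambda^*-\ve_0\}$ satisfies $\fm_z(y,y)\gtrsim\|y\|^2$ on $Y$ and, for all $j$,
\begin{equation}\label{good}
\theta_j\sim1,\qquad d(\xi_j)\gtrsim1,\qquad\sum_{i\ne j}|\xi_i-\xi_j|^{-s}\lesssim k .
\end{equation}
In particular $D$ is compact.
\end{lemma}
\begin{proof}
Let $z\in\cM$ satisfy $\Lambda(z)\ge\Lambda^*-1$. By Lemma~\ref{mean} and an argument with subsequences, uniformly in such $z$,
\[
\Lambda_0(z)\sim k,\qquad\fm_z(y,y)\gtrsim\|y\|^2,\qquad\int e_1\,d\sigma_z\gtrsim1,\qquad\max_j\theta_j^\beta=o(k).
\]
Since $G\ge-C$ and $\Lambda_0(z)>0$, we also have $\sum_{i\ne j}\theta_i\theta_j|G_{ij}|\lesssim k^2$.

\emph{Step 1: Lagrange multipliers.} For any configuration $z'$ define
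\begin{equation}\label{Lag}
\cL(z')=\Lambda_0(z')+\sum_j\theta_j'\,\eta_z(\xi_j')-A\sum_j(\theta_j')^\beta .
\end{equation}
We choose $A\in\R$ and $\eta_z\in Y$ so that $(t,\zeta)\mapsto\cL(z_{t,\zeta})$ is stationary at $0$. The equation for $t$ gives $A=2\Lambda_0(z)/(\beta k)\sim1$. The equation for $\zeta$ has the form $\fm_z(\eta_z,\zeta)=O(\|\zeta\|)$. It determines $\eta_z$, which is bounded and depends smoothly on $z$. On $\cM$ we have $\cL=\Lambda_0-Ak$.

\emph{Step 2: a good place for one bubble.} Fix $j$ and put
\[
w(x)=\eta_z(x)-\frac1k\sum_{i\ne j}\theta_iG(x,\xi_i).
\]
The terms of $\cL$ that involve the $j$-th bubble add up to $\theta_jw(\xi_j)-A\theta_j^\beta$. By Lemma~\ref{Green},
\begin{equation}\label{wb}
w(x)\le Cd(x),\qquad\frac1k\sum_{i\ne j}\theta_i|G(x,\xi_i)|\le C+w(x)^- .
\end{equation}
Here is where we use $\lambda>\lambda_1$:
\[
\int we_1=\frac1{\lambda-\lambda_1}\cdot\frac1k\sum_{i\ne j}\theta_ie_1(\xi_i)\gtrsim1 .
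\]
So there is a point $x_0$, different from the $\xi_i$, with $w(x_0)\gtrsim1$. Hence there is $\theta_0\sim1$ with $\theta_0w(x_0)-A\theta_0^\beta\ge3c_0$. The constant $c_0\in(0,1)$ is independent of $k$, $z$ and $j$. We take $\ve_0=c_0$, and now assume that $z\in D$.

\emph{Step 3: comparison.} Let $z'$ be obtained from $z$ by replacing $(\theta_j,\xi_j)$ with $(\theta_0,x_0)$. Put $\vartheta=(1+\theta_j^\beta)/k=o(1)$ and $E=1+\theta_j^\beta+\theta_jw(\xi_j)^-$. By $(*)$ there is $z''=z'_{t,\zeta}\in\cM$ with $(t,\zeta)=O(\vartheta)$.

The gradient of $(t,\zeta)\mapsto\cL(z'_{t,\zeta})$ at $0$ differs from the corresponding gradient at $z$, which is zero, only by terms that involve the old or the new $j$-th bubble. By \eqref{wb} it is $O(E)$. The second derivatives are $O(k)$. Hence
\[
|\cL(z'')-\cL(z')|\lesssim\vartheta E+k\vartheta^2=o(E).
\]
Also $|\cP(z'')-\cP(z)|\lesssim k^{-3/5}(\theta_j+\theta_0+k\vartheta)=o(E)$. Since $\Lambda(z'')\le\Lambda(z)+\ve_0$, we get
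\[
3c_0-\big(\theta_jw(\xi_j)-A\theta_j^\beta\big)\le\cL(z')-\cL(z)\le c_0+o(E).
\]
For large $k$ this implies
\[
\theta_jw(\xi_j)^+\ge c_0+\tfrac12A\theta_j^\beta .
\]
Together with $w\le Cd$, this gives $\theta_j\sim1$, $d(\xi_j)\gtrsim1$ and $w(\xi_j)>0$, for every $j$. By \eqref{wb} we then have $\sum_{i\ne j}|G_{ij}|\lesssim k$, and Lemma~\ref{Green} gives the last bound in \eqref{good}.
\end{proof}

Below, a hat denotes truncation of a real number to the interval $[-\log k,\log k]$. By \eqref{good}, the truncations will have no effect near $D$.

\subsection{The case $N=4$}
\begin{proof}[Proof of Theorem~\ref{T1}, case {\rm(a)}]
Take $\lambda_*=\lambda$ and the small perturbation
\begin{equation}\label{P4}
\cP(z)=\frac1k\sum_j\hat\theta_j^2\Big(a\log\hat\theta_j-\frac12\widehat{R(\xi_j)}\Big).
\end{equation}
Set $\mu=\exp(-\Lambda^*/a-\frac12)$. Then $L\sim k$, by Lemma~\ref{mean}. For $z$ near $D$, and for bounded $t\in\R$ and $v_1,v_2\in Y$, put
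\[
q_j=\mu e^t\theta_je^{\zeta(\xi_j)},\qquad y=k\mu e^t(\eta_z+\omega),\qquad\zeta=k^{-3/4}(v_1-v_2),\qquad\omega=k^{-1/4}(v_1+v_2).
\]
The variables $(t,v_1,v_2,z)$ are local coordinates on the parameter space. By Lemma~\ref{move}, the parameters are admissible for some fixed $M$.

Let $\Phi=(\cJ-kS_N)/(k\mu^2)$. We have $Q(y,y)=0$, $Ak=\Lambda_0(z)$ and $a\log\mu=-\Lambda^*-\frac a2$. So \eqref{model}, \eqref{Lag} and Proposition~\ref{exp} give
\begin{align*}
\Phi=e^{2t}\Big[&\cL(z_{0,\zeta})+\cP(z_{0,\zeta})+\sum_j\theta_je^{\zeta(\xi_j)}\omega(\xi_j)\\
&+\Big(\Lambda_0(z)-\Lambda^*+at-\frac a2\Big)\frac1k\sum_j\theta_j^2e^{2\zeta(\xi_j)}\Big]+o(1).
\end{align*}
Here and in \eqref{Phi4}, the terms $o(1)$ are small together with their derivatives in $(t,v_1)$.

We now simplify the bracket. Since $\cL(z)=0$ and $\cL$ is stationary, $\cL(z_{0,\zeta})=O(k\|\zeta\|^2)=O(k^{-1/2})$. Since $\Pi\sigma_z=0$, the third term is $k\,\fm_z(\zeta,\omega)+O(k^{-3/4})$. On $D$ we have $\cP=O(1)$, hence $\Lambda_0(z)-\Lambda^*=O(1)$. Therefore
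\begin{equation}\label{Phi4}
\Phi=e^{2t}\Big[\Theta+a\Big(t-\frac12\Big)+\fm_z(v_1,v_1)\Big]+o(1),\qquad\Theta=\Lambda(z)-\Lambda^*-\fm_z(v_2,v_2).
\end{equation}
Fix a small $\varrho>0$ with $\varrho^{3/2}<\ve_0$. We apply Lemma~\ref{Waz} with
\[
B=\{(t,v_1):t^2+\|v_1\|^2\le\varrho^2\},\qquad D'=\{(z,v_2):\Theta\ge-\varrho^{3/2}\}.
\]
The set $D'$ is compact by Lemma~\ref{move}. On $\partial B\times D'$ the radial derivative of $\Phi$ is
\[
2e^{2t}\big[at^2+(1+t)\fm_z(v_1,v_1)+t\Theta\big]+o(1)\ge c\varrho^2-C\varrho^{5/2}+o(1)>0 .
\]
On $B\times\partial D'$ we have $\Phi\le-\frac a2-\frac12\varrho^{3/2}+C\varrho^2+o(1)$. On the other hand, $e^{2t}(t-\frac12)\ge-\frac12$. So if $z_*$ maximizes $\Lambda$ and $v_2=0$, then $\Phi\ge-\frac a2+o(1)$ on $B$. Thus $\cJ$ has a critical point, which gives a solution $u_k$ by Lemma~\ref{nat}.

By \eqref{shape} and Proposition~\ref{exp}, $\|v_k\|\lesssim\delta$ and $J(u_k)=kS_N+O(\delta^2)$. The statements on $\mu_j$ and $\xi_j$ follow from \eqref{adm} and Lemma~\ref{mean}. Finally, testing \eqref{BN} with $e_1$ shows that every nontrivial solution changes sign when $\lambda\ge\lambda_1$.
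\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2} for $N=4$]
Take $\lambda_*=\lambda_\kappa$. Let $z=(\eta,\boldsymbol\theta,\boldsymbol\xi)$ with $\eta\in Y$ and $\sum\theta_j^2=k$. With $\cP$ as in \eqref{P4}, but without truncation, define
\[
\Lambda(z)=\frac1{k\ve}\Big[\sum_j\theta_j\eta(\xi_j)-\frac12\|\eta\|_2^2\Big]+\Lambda_0+\cP .
\]
Let $\Lambda^*$ be the maximum of $\Lambda$ on the compact set given by
\[
\|\eta\|\le M_0,\qquad\theta_j\ge\frac1{M_0},\qquad d(\xi_j)\ge\frac1{M_0},\qquad\sum_{i\ne j}|\xi_i-\xi_j|^{-2}\le\frac{M_0}\ve ,
\]
where $M_0$ is large and fixed. On this set $\Lambda_0+\cP\le C$. By the Cauchy--Schwarz inequality, the bracket is at most $k^2h_*^2/2$. Equality holds exactly when all $\theta_j=1$ and $\eta=kh_*e$, where $\|e\|_2=1$ and $e(\xi_j)=h_*$ for all $j$. Placing the $\xi_j$ at mutual distances $\sim\ve^{1/4}$ around a maximum point of such an $e$, we see that $\ve\Lambda^*\to kh_*^2/2$.

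Consequently, on $\{\Lambda\ge\Lambda^*-1\}$ the bracket tends to its maximum and $\ve\Lambda_0\to0$. The latter gives $\sum_{i\ne j}|\xi_i-\xi_j|^{-2}=o(1/\ve)$. So this superlevel set lies in the interior of the compact set.

Put $\mu=\exp(-\Lambda^*/a-\frac12)$, $q_j=\mu e^t\theta_j$ and $y=\mu e^t\eta/\ve$. These parameters are admissible, because $L\sim1/\ve$. Since $Q(y,y)=-\ve\|y\|_2^2$, Proposition~\ref{exp} gives \eqref{Phi4} without the variables $v_1,v_2$. As before, Lemma~\ref{Waz} yields a critical point. We have $\ve|\log\mu|\to kh_*^2/(2a)$, with $a$ evaluated at $\lambda_\kappa$. Moreover $\|y\|\sim\delta$, and the right side of \eqref{shape} is $o(\delta)$. As $\lambda>\lambda_1$, the solution changes sign.
\end{proof}

\subsection{The case $N=5$}
\begin{proof}[Proof of Theorem~\ref{T1}, case {\rm(b)}]
Take $\lambda_*=\lambda$, so that $Y=\{0\}$. Set $\mu=1/k$ and $\tau=(2a/(3\Lambda_0^*))^{3/2}\sim k^{-3/2}$, and let
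\[
\cP(z)=-\frac1{2k}\sum_j\widehat{R(\xi_j)}\,\hat\theta_j^2-\frac{\cT(0,\tau\boldsymbol\theta,\boldsymbol\xi)}{k\tau^2}.
\]
By \eqref{TLip}, the Lipschitz constant of $\cP$ in $\theta_j$ is $O(k^{-2/3}(\log k)^{7/3})$. So $\cP$ is a small perturbation. For $z$ near $D$ and $|X|\le1$, put $t=X/\sqrt k$ and $q_j=\tau e^t\theta_j$. These parameters are admissible by Lemma~\ref{move}.

Let $\Phi=(\cJ-kS_N)/(k\tau^2)$, and note that $k\tau^2\sim\mu^2$. Replacing $\boldsymbol\theta$ by $e^t\boldsymbol\theta$ changes $\cP$ by $O(k^{-1/10})$. So Proposition~\ref{exp} gives
\begin{align*}
\Phi&=e^{2t}\Lambda_0(z)-\tfrac32\Lambda_0^*e^{4t/3}+\cP(z)+o(1),\\
\partial_X\Phi&=2k^{-1/2}\big(e^{2t}\Lambda_0(z)-\Lambda_0^*e^{4t/3}\big)+o(1).
\end{align*}
On $D$ we have $\Lambda_0(z)=\Lambda_0^*+O(k^{2/5})$. Hence
\begin{equation}\label{Phi5}
\Phi=C_k+\Lambda(z)+bX^2+o(1),\qquad\partial_X\Phi=2bX+o(1),
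\end{equation}
where $C_k$ depends only on $k$ and $b=I_\lambda/3>0$. Fix $\varrho\in(0,1)$ with $b\varrho^2<\ve_0/2$. Lemma~\ref{Waz} applies with $B=[-\varrho,\varrho]$ and with $z_*$ a maximizer of $\Lambda$. We conclude as in case (a).
\end{proof}

In the two remaining proofs $\lambda_*$ is an eigenvalue and $\mu=\delta^2$. We write
\[
\Lambda_1=\sum_j\big(\theta_j\eta(\xi_j)-a\theta_j^{4/3}\big),\qquad\Lambda_2=\frac{\delta^2}2\sum_{i\ne j}\theta_i\theta_jG_{ij},
\]
and for $h>0$ we put $\chi(h)=\max_{\theta>0}(\theta h-a\theta^{4/3})=27h^4/(256a^3)$. This maximum is attained only at $\theta(h)=(3h/(4a))^3$.

\begin{proof}[Proof of Theorem~\ref{T1}, case {\rm(c)}]
Take $\lambda_*=\lambda$. Let $\Sigma=\{\eta\in Y:\|\eta\|_{10/3}=1\}$, which is a compact $C^3$ manifold, and set
\[
h_*=\max_{\eta\in\Sigma}\max_\Omega\eta,\qquad\delta=(4k\chi(h_*))^{-3/2},\qquad\overline\theta=(2h_*/a)^3 .
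\]
Then $\mu\sim k^{-3}$. Consider $\Lambda=\Lambda_1-\Lambda_2$ on the manifold of all $z=(\eta,\boldsymbol\theta,\boldsymbol\xi)$ with $\eta\in\Sigma$, $0<\theta_j<2\overline\theta$ and distinct $\xi_j\in\Omega$. Let $\Lambda^*=\sup\Lambda$, $\ve_0=\frac12\chi(h_*/4)$ and $D=\{\Lambda\ge\Lambda^*-\ve_0\}$.

Always $\Lambda_1\le k\chi(h_*)$ and $\Lambda_2\ge-C/k$. For a lower bound on $\Lambda^*$, take $\eta$ and $x_*$ with $\eta(x_*)=h_*$, and take $\theta_j=\theta(h_*)$. By averaging, there are $k$ points in $B(x_*,k^{-2/5})$ with $\sum_{i\ne j}|\xi_i-\xi_j|^{-3}\lesssim k^{16/5}$. Since $\nabla\eta(x_*)=0$, this gives $\Lambda^*\ge k\chi(h_*)-Ck^{1/5}$. Therefore
\begin{equation}\label{L12}
\Lambda_1=k\chi(h_*)+O(k^{1/5}),\qquad\Lambda_2=O(k^{1/5})\qquad\text{on }D .
\end{equation}
In particular $\max_\Omega\eta\ge h_*/2$ on $D$.

Let $z\in D$, fix $j$, and put $w=\eta-\delta^2\sum_{i\ne j}\theta_iG(\cdot,\xi_i)$. Then $w\le\min\{2h_*,Cd\}$ and $\|w-\eta\|_1\lesssim k\delta^2\to0$. The functions in $\Sigma$ are uniformly Lipschitz, so $w(x_0)\ge h_*/4$ at some point $x_0$. Compare $z$ with the configuration in which $(\theta_j,\xi_j)$ is replaced by $(\theta(h_*/4),x_0)$. This gives
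\[
\theta_jw(\xi_j)-a\theta_j^{4/3}\ge\chi(h_*/4)-\ve_0=\ve_0 .
\]
It follows that $1\lesssim\theta_j\le\overline\theta$, $d(\xi_j)\gtrsim1$ and $w(\xi_j)>0$, for every $j$. The last inequality gives $\sum_{i\ne j}|\xi_i-\xi_j|^{-3}\lesssim\delta^{-2}=L$. Hence $D$ is compact, and the parameters
\[
y=\delta e^t\eta,\qquad q_j=\delta^3e^{3t}\theta_j,\qquad t=X/\sqrt k,\quad|X|\le1,
\]
are admissible for $z\in D$.

Let $\Phi=(\cJ-kS_N)/\delta^4$. Here $\cT=O(\mu^{13/6})$ and $Q(y,y)=0$. By Proposition~\ref{exp} and the choice of $\delta$,
\[
\Phi=-\tfrac65k\chi(h_*)e^{10t/3}+e^{4t}\Lambda_1-e^{6t}\Lambda_2+o(1),
\]
and the $X$-derivative of the error is also $o(1)$. In view of \eqref{L12}, this is \eqref{Phi5} with $b=\frac43\chi(h_*)$. We conclude as in case (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2} for $N=5$]
Take $\lambda_*=\lambda_\kappa$, $\delta=\ve^{3/4}$, $y=\delta\eta$ and $q_j=\delta^3\theta_j$. By Proposition~\ref{exp}, on the admissible set,
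\[
\cJ=kS_N+\delta^{10/3}\mathcal F(\eta)+\delta^4\big(\Lambda_1-\Lambda_2+o(1)\big),\qquad\mathcal F(\eta)=\tfrac12\|\eta\|_2^2-\tfrac3{10}\|\eta\|_{10/3}^{10/3}.
\]
The set $\mathcal Z$ of maximizers of $\mathcal F$ on $Y$ is compact and symmetric, and it does not contain $0$. So $h_*=\max_{\eta\in\mathcal Z}\max_\Omega\eta$ is positive. Fix $M$ large, and maximize $\cJ$ on the admissible set, which is compact.

As a competitor take $\eta\in\mathcal Z$ attaining $h_*$, weights $\theta_j=\theta(h_*)$, and points at mutual distances $\sim\delta^{1/3}$ around a maximum point of $\eta$. For this choice $\Lambda_1-\Lambda_2=k\chi(h_*)+o(1)$. Since $\Lambda_1\le C$ and $\Lambda_2\ge-o(1)$, every maximizer of $\cJ$ satisfies
\[
\operatorname{dist}(\eta,\mathcal Z)\to0,\qquad\Lambda_1-\Lambda_2\ge k\chi(h_*)-o(1).
\]
Each term of $\Lambda_1$ is then at most $\chi(h_*)+o(1)$. This forces $\eta(\xi_j)\to h_*$, $\theta_j-\theta(h_*)\to0$ and $\Lambda_2\to0$. The last limit gives $\sum_{i\ne j}|\xi_i-\xi_j|^{-3}=o(L)$. So the maximizer is an interior point, and Lemma~\ref{nat} gives a solution with the stated form. The solution is positive somewhere near $\xi_1$. It is also negative somewhere, because $\|u_\ve+y\|_1=o(\delta)$ while $\int y^+\sim\delta$.
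\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
The $L^{2^*}$-norm of each of our solutions on $B(\xi_1,\mu_1)$ is bounded below, so their $L^\infty$-norms tend to infinity. This gives the first claim; for $N=4$ and $\lambda=\lambda_1$ we use Theorem~\ref{T2}.

Every solution satisfies $\|u^-\|^2=\lambda\|u^-\|_2^2+\|u^-\|_{2^*}^{2^*}$. In Theorem~\ref{T1} we have $u_k^-\le|v_k|$, so $\|u_k^-\|\to0$. If $0<\lambda<\lambda_1$, the same identity gives $(1-\lambda/\lambda_1)\|u^-\|^2\le S^{-2^*/2}\|u^-\|^{2^*}$. Then $\|u^-\|$ is bounded away from zero over all sign-changing solutions.
\end{proof}

\end{document}
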